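\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\title{Dense infinite $B_h$ sequences from a tower of finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\begin{abstract}
For every $h\ge 6$ we construct an explicit infinite $B_h$ sequence $\B$ whose growth exponent exceeds the exponent $\sqrt{(h-1)^2+1}-(h-1)$ of Ruzsa, Cilleruelo and Tesoro. That exponent is asymptotic to $1/(2h)$, whereas our sequences satisfy
$$\B(x)\gg x^{c/h},\qquad c=\frac{\sqrt{17}-3}{2}=0.5615\ldots$$
\end{abstract}

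\maketitle

\section{Introduction}

A set $\B$ of positive integers is a $B_h$ sequence ($h\ge 2$) if the equation
\[
 b_1+\cdots+b_h=b_1'+\cdots+b_h'\qquad (b_i,b_i'\in\B)
\]
holds only when the two sides have the same terms, counted with multiplicity. We write $\B(x)=|\B\cap[1,x]|$. Counting sums shows that $\B(x)\ll x^{1/h}$, and the finite sets of Bose and Chowla \cite{BC} have this order of magnitude. It is much harder to make a single infinite sequence dense at all scales. We refer to \cite{O} for a guide to the literature.

Erd\H{o}s conjectured that for each $\epsilon>0$ some $B_h$ sequence satisfies $\B(x)\gg x^{1/h-\epsilon}$. The greedy algorithm gives the exponent $1/(2h-1)$. For $h=2$, Ajtai, Koml\'os and Szemer\'edi \cite{AKS} gained a power of $\log x$, and Ruzsa \cite{R} raised the exponent to $\sqrt2-1$. Cilleruelo and Tesoro \cite{CT} extended Ruzsa's theorem to $h=3,4$, obtaining
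\begin{equation}\label{eq:old}
 \B(x)=x^{1/c_h+o(1)},\qquad c_h=\sqrt{(h-1)^2+1}+(h-1).
\end{equation}
Cilleruelo \cite{C} then proved \eqref{eq:old} for all $h$. As far as we know this is the best published exponent; see also the recent account in \cite{WY}. For $h\ge3$ the proofs are probabilistic. Since $2h-2<c_h<2h-1$, the exponent in \eqref{eq:old} is asymptotic to the greedy one as $h\to\infty$.

We improve \eqref{eq:old} for every $h\ge 6$, and by a constant factor in the exponent when $h$ is large. Put $\lambda_6=10$ and, for $h\ge7$,
\begin{equation}\label{eq:lambda}
 \lambda_h=\begin{cases}
 \frac14\bigl(3h+4+\sqrt{17h^2-48h+32}\,\bigr)&\text{if $h$ is even},\\[3pt]
 \frac14\bigl(3h+3+\sqrt{17h^2-46h+33}\,\bigr)&\text{if $h$ is odd}.
 \end{cases}
\end{equation}

\begin{thm}\label{thm:main}
For every $h\ge6$ and every $\epsilon>0$ there is an explicit infinite $B_h$ sequence $\B$ such that
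\[
 \B(x)\gg x^{1/\lambda_h-\epsilon}
\]
for all large $x$. Moreover $\lambda_h\le 2h-2<c_h$ and $\lambda_h<\frac{3+\sqrt{17}}4\,h$. In particular, for small $\epsilon$,
\[
 \B(x)\gg x^{\frac{\sqrt{17}-3}{2h}}.
\]
\end{thm}

The table compares the reciprocals of the two exponents.
\[
\begin{array}{c|ccccccc}
 h&6&7&8&9&10&20&100\\ \hline
 c_h&10.10&12.08&14.07&16.06&18.06&38.03&198.01\\
 \lambda_h&10&11.83&13.78&15.39&17.35&35.16&177.62
\end{array}
\]

In \cite{R,CT,C} each term of the sequence stores a truncated logarithm or argument of a prime. Small terms are truncated earlier than large ones, and this creates repeated sums which have to be deleted. We truncate nothing, and we use no random choices. Our terms store the values, at a fixed finite set of points, of polynomials over the tower $\F_q\subset\F_{q^2}\subset\F_{q^4}\subset\cdots$. One family of polynomials already reaches the exponent $1/h$ at each level of the tower, but the levels are far apart. We fill the gaps with a second family, made of \emph{even} polynomials, which need less space because $f(-t)=f(t)$. If at most half of the polynomials in a sum are even, a degree count identifies all of them. Otherwise the quotient $f(-t)/f(t)$, which does not see the even polynomials, identifies the remaining ones.

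Several ingredients are borrowed. The degree count is the argument of Bose and Chowla \cite{BC}; see Derksen \cite{D} for a generalization of their sets. Discrete logarithms of irreducible polynomials, written as digits which produce no carries, were used for infinite sequences by Cilleruelo \cite{C}, following Ruzsa \cite{R}. The quotient $f(-t)/f(t)$ is a polynomial analogue of the Gaussian argument used in \cite{CR,CT}.

Theorem \ref{thm:main} falls short of Erd\H{o}s's conjecture, which would allow $h$ in place of $\lambda_h$. We also obtain no improvement on \eqref{eq:old} for $h\le5$.

\section{The tower of finite fields}

Let $q$ be an odd prime and write
\[
 Q_k=q^{2^k},\qquad K_k=\F_{Q_k},\qquad K=\bigcup_{k\ge0}K_k .
\]
An irreducible polynomial of odd degree over $K_k$ stays irreducible over $K$, because all the extensions in the tower have degree a power of $2$.

Fix a positive integer $T$. We first encode the group $\Gamma=(K^*)^T$ in the integers. Choose a generator $g_k$ of each $K_k^*$. For $k\ge0$ and $1\le i\le T$, let $\gamma_{kT+i}\in\Gamma$ have $g_k$ in position $i$ and $1$ elsewhere. Let $H_l$ be the subgroup generated by $\gamma_1,\dots,\gamma_l$, with $H_0=\{1\}$, and put $N_l=|H_l|/|H_{l-1}|$. Thus
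\begin{equation}\label{eq:H}
 H_{(k+1)T+i}=(K_{k+1}^*)^i\times(K_k^*)^{T-i}\qquad(k\ge0,\ 0\le i\le T).
\end{equation}
Every $v\in\Gamma$ is uniquely a finite product $\prod_l\gamma_l^{x_l}$ with $0\le x_l<N_l$. We define
\[
 \psi(v)=\sum_{l\ge1}x_l\,h^{l-1}|H_{l-1}|.
\]

We also need sets which interpolate between the groups \eqref{eq:H}. For real $\theta\in[0,T]$ put $i=\lfloor\theta\rfloor$, $l=(k+1)T+i$, $y=\lceil Q_k^{\theta-i}\rceil$ and
\begin{equation}\label{eq:R}
 R_k(\theta)=\bigcup_{0\le x<y}\gamma_{l+1}^{\,x}H_l\ \subset\ (K_{k+1}^*)^T .
\end{equation}

\begin{lem}\label{lem:digits}
The map $\psi$ is injective and has the following properties.
\begin{enumerate}
\item[i)] If $\psi(v_1)+\cdots+\psi(v_h)=\psi(v_1')+\cdots+\psi(v_h')$, then $v_1\cdots v_h=v_1'\cdots v_h'$.
\item[ii)] If $v\in R_k(\theta)$, then $\psi(v)+1\le 2h^{(k+2)T}Q_k^{T+\theta}$.
\end{enumerate}
\end{lem}

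\begin{proof}
The $x_l$ are the digits of $\psi(v)$ in the mixed radix system with radices $hN_1,hN_2,\dots$, so $\psi$ is injective. A sum of $h$ digits in position $l$ is less than $hN_l$, so there are no carries. The equation in i) therefore says that the total exponent of each $\gamma_l$ is the same on both sides. This proves i).

In ii), with the notation of \eqref{eq:R}, we have $x_{l+1}<y$ and all later digits vanish. Hence $\psi(v)+1\le y\,h^l|H_l|$. Now use $y\le2Q_k^{\theta-i}$ and $|H_l|\le Q_k^{T+i}$.
\end{proof}

As a first application we give a short construction which attains the conjectured exponent at every level of the tower.

\begin{thm}\label{thm:warm}
Let $q>h$ and $T=h$. Then
\[
 \A=\{1+\psi(1-\alpha,2-\alpha,\dots,h-\alpha):\ \alpha\in K\setminus\F_q\}
\]
is a $B_h$ sequence, and $\A(X_k)=X_k^{1/h+o(1)}$ along a sequence $X_k\to\infty$ with $X_{k+1}=X_k^{2+o(1)}$.
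\end{thm}

\begin{proof}
Suppose that $\alpha_1,\dots,\alpha_h$ and $\alpha_1',\dots,\alpha_h'$ give the same sum. By Lemma \ref{lem:digits} i), the monic polynomials $\prod_i(t-\alpha_i)$ and $\prod_i(t-\alpha_i')$, of degree $h$, agree at $t=1,\dots,h$. So they are equal and have the same roots. By Lemma \ref{lem:digits} ii) with $\theta=0$, the numbers $X_k=2h^{(k+2)h}Q_k^h=Q_k^{h+o(1)}$ satisfy $\A(X_k)\ge Q_k-q$. The matching upper bound holds for any $B_h$ sequence.
\end{proof}

Between $X_k$ and $X_{k+1}$ this only guarantees the exponent $1/(2h)$. The second family of polynomials is designed for these intermediate scales.

\section{Proof of Theorem \ref{thm:main}}

The construction depends on odd integers $m,n\ge3$ and on an integer $r$, subject to
\begin{equation}\label{eq:par}
 n<m<2n,\qquad m\le r\le s:=hn.
\end{equation}
They will be chosen later. We put $T=s+r$ and take a prime $q>2s$, so that $0,\pm1,\dots,\pm s$ are distinct in $\F_q$. Implied constants may depend on all these parameters.

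\subsection{The construction}

Let $\mathcal I_d$ be the set of monic irreducible polynomials of degree $d$ in $K[t]$. The polynomials $p\in\mathcal I_m$ and the polynomials $g(t^2)$ with $g\in\mathcal I_n$ have no roots in $K$. They are also pairwise coprime. This is clear within each kind, and a common root $\alpha$ of $p(t)$ and $g(t^2)$ would give extensions $K(\alpha^2)\subset K(\alpha)$ of degrees $n$ and $m$ over $K$, although $n\nmid m$.

Call such a polynomial $f$ \emph{admissible} if $f(2)/f(1)$ is a cube in $K$. This restriction costs only a constant factor, and it is needed only for $h=6$. Our two families are
\[
 \Pp=\{p\in\mathcal I_m:\ p\text{ admissible}\},\qquad
 \E=\{g(t^2):\ g\in\mathcal I_n,\ g(t^2)\text{ admissible}\}.
\]
We evaluate them on the set of $T$ points
\[
 \Omega=\{1,\dots,s\}\cup\{-i:\ s-r<i\le s\},
\]
and record the values in the form
\begin{equation}\label{eq:V}
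 V(f)=\Bigl(f(1),\dots,f(s),\ \Bigl(\frac{f(-i)}{f(i)}\Bigr)_{s-r<i\le s}\Bigr)\in\Gamma .
\end{equation}
For $f\in\E$ the last $r$ coordinates are equal to $1$. So at each level of the tower the even polynomials are encoded by smaller integers than most of the others. Define
\[
 b_f=(h+1)\,\psi(V(f))+\begin{cases}1&\text{if }f\in\E,\\ 2&\text{if }f\in\Pp.\end{cases}
\]

For $p\in\mathcal I_m$ let $p^*(t)=-p(-t)\in\mathcal I_m$. We have $p^*\ne p$ because $p(0)\ne0$. If both $p$ and $p^*$ lie in $\Pp$, then $b_p\ne b_{p^*}$, since two distinct monic polynomials of degree $m$ cannot agree at $s\ge m$ points. From each such pair we discard the polynomial with the larger integer, and we call the remaining family $\Pp_0$. Then
\begin{gather}
 p\in\Pp_0\ \Longrightarrow\ p^*\notin\Pp_0,\label{eq:star}\\
 \#\{p\in\Pp_0:\ b_p\le x\}\ge\tfrac12\,\#\{p\in\Pp:\ b_p\le x\}\quad\text{for all }x.\label{eq:half}
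\end{gather}
Our sequence is
\[
 \B=\{b_f:\ f\in\Pp_0\cup\E\}.
\]

The next lemma counts its elements. Its proof is deferred to \S\ref{sec:count}. We write $C_k=2(h+1)h^{(k+2)T}$ and note that $C_k$ and $C_{k+1}$ are $Q_k^{o(1)}$.

\begin{lem}\label{lem:count}
For large $k$, uniformly in the real number $u$, we have
\begin{enumerate}
\item[i)] $\B(C_kQ_k^{T+s-u})\gg Q_k^{2n-u}$ if $0\le u\le 2n-m$,
\item[ii)] $\B(C_kQ_k^{2T-u})\gg Q_k^{2m-u}$ if $0\le u\le 2(m-n)$.
\end{enumerate}
\end{lem}

\subsection{The repeated sums}

Suppose that
\begin{equation}\label{eq:sum}
 b_{f_1}+\cdots+b_{f_h}=b_{f_1'}+\cdots+b_{f_h'}\qquad(f_i,f_i'\in\Pp_0\cup\E).
\end{equation}
We call \eqref{eq:sum} \emph{trivial} if $(f_i')$ is a permutation of $(f_i)$. Reducing modulo $h+1$ shows that both sides contain the same number $j$ of members of $\Pp_0$. So we can write
\[
 f_1\cdots f_h=P(t)G(t^2),\qquad f_1'\cdots f_h'=\widetilde P(t)\widetilde G(t^2),
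\]
where $P,\widetilde P$ are the products of the factors from $\Pp_0$. They are monic of degree $jm$, and $G,\widetilde G$ are monic of degree $(h-j)n$. Lemma \ref{lem:digits} i) gives $\prod_iV(f_i)=\prod_iV(f_i')$. By \eqref{eq:V}, this means that
\[
 W(t)=P(t)G(t^2)-\widetilde P(t)\widetilde G(t^2)
\]
vanishes on $\Omega$. As the members of $\Pp_0\cup\E$ are pairwise coprime, \eqref{eq:sum} is trivial whenever $W=0$.

We also consider the odd polynomial
\[
 D(t)=P(t)\widetilde P(-t)-P(-t)\widetilde P(t).
\]
Expanding the left side verifies the identity
\begin{equation}\label{eq:identity}
 W(t)\widetilde P(-t)-W(-t)\widetilde P(t)=G(t^2)D(t).
\end{equation}
Since $G$ has no roots in $K$, it follows that $D$ vanishes at $\pm i$ for $s-r<i\le s$. It also vanishes at $0$, so it has at least $2r+1$ roots.

\begin{lem}\label{lem:two}
The equation \eqref{eq:sum} is trivial in each of the following cases:
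\begin{enumerate}
\item[i)] $jm+2(h-j)n\le T$,
\item[ii)] $jm\le r$.
\end{enumerate}
\end{lem}

\begin{proof}
i) The polynomial $W$ is a difference of two monic polynomials of degree $jm+2(h-j)n\le T$. So $\deg W<T=|\Omega|$, and $W=0$.

ii) Here $\deg D\le2jm<2r+1$, so $D=0$. By \eqref{eq:star}, $P(t)$ and $P(-t)$ are coprime. Hence $P$ divides $\widetilde P$, and so $P=\widetilde P$. The vanishing of $W$ on $\Omega$ now shows that $G$ and $\widetilde G$ agree at the $s$ distinct points $1^2,\dots,s^2$. They are monic of degree $(h-j)n\le s$, so they are equal, and $W=0$.
\end{proof}

From now on $\delta=0$ if $h$ is even and $\delta=1$ if $h$ is odd.

\begin{prop}\label{prop:general}
Let $m,n\ge3$ be odd, with $n<m<2n$, and let $r=\frac{h+\delta}2\,m-\delta n$. Then \eqref{eq:par} holds and $\B$ is a $B_h$ sequence.
\end{prop}

\begin{proof}
From $n<m<2n$ we get $m\le\frac{h-\delta}2m\le r\le hn$. If $j\le\frac{h-\delta}2$, then $jm\le r$ and Lemma \ref{lem:two} ii) applies. Otherwise $j\ge\frac{h+\delta}2$. Since $m<2n$, we then have
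\[
 jm+2(h-j)n\le\frac{h+\delta}2\,m+(h-\delta)n=T,
\]
and Lemma \ref{lem:two} i) applies.
\end{proof}

For $h=6$ we need to save one evaluation point. Both parts of Lemma \ref{lem:two} then fail for $j=3$, but by so little that the identity \eqref{eq:identity} settles this case.

\begin{prop}\label{prop:six}
If $h=6$, $m=5$, $n=3$, $r=14$ and $q=37$, then $\B$ is a $B_6$ sequence.
\end{prop}

\begin{proof}
Here $s=18$ and $T=32$. Lemma \ref{lem:two} ii) covers $j\le2$ and Lemma \ref{lem:two} i) covers $j\ge4$. Let $j=3$ and suppose that $W\ne0$. We have $\deg W\le32$ and, since $D$ is odd, $\deg D\le29$. We already know $32$ roots of $W$ and $29$ roots of $D$. Therefore
\[
 W(t)=a\,U(t)Z(t),\qquad D(t)=a'\,t\,Z(t),
\]
where $a\in K^*$, $a'\in K$ and
\[
 U(t)=\prod_{i=1}^4(t-i),\qquad Z(t)=\prod_{i=5}^{18}(t^2-i^2).
\]
Dividing \eqref{eq:identity} by the even polynomial $Z$, we obtain
\[
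 a\bigl(U(t)\widetilde P(-t)-U(-t)\widetilde P(t)\bigr)=a'\,t\,G(t^2).
\]
At $t=1$ and $t=2$ this reads
\[
 -120\,a\,\widetilde P(1)=a'\,G(1),\qquad -360\,a\,\widetilde P(2)=2a'\,G(4).
\]
The left sides are nonzero, so we may divide:
\[
 \frac32=\frac{G(4)}{G(1)}\cdot\frac{\widetilde P(1)}{\widetilde P(2)} .
\]
By admissibility the right side is a cube in $K$. However $3/2=20$ is not a cube in $\F_{37}$, because $20^{12}\equiv26\pmod{37}$. So $t^3-20$ is irreducible over $\F_{37}$, and hence over $K$. This is a contradiction.
\end{proof}

\subsection{Last step in the proof of the theorem}

Let $x$ be large. Choose $k$ with $C_kQ_k^T\le x<C_{k+1}Q_{k+1}^T$, and let $\theta$ be the largest number in $[0,T]$ with $C_kQ_k^{T+\theta}\le x$. Since $Q_{k+1}=Q_k^2$, we have $x=Q_k^{T+\theta+o(1)}$. Put
\[
 \theta_1=s-(2n-m),\qquad \theta_2=T-2(m-n).
\]
By \eqref{eq:par}, $0<\theta_1<s<\theta_2<T$. Lemma \ref{lem:count} gives $\B(x)\gg Q_k^{e(\theta)}$, where
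\[
 e(\theta)=\begin{cases}
 m&\text{if }0\le\theta\le\theta_1,\\
 m+\theta-\theta_1&\text{if }\theta_1\le\theta\le s,\\
 2n&\text{if }s\le\theta\le\theta_2,\\
 2n+\theta-\theta_2&\text{if }\theta_2\le\theta\le T.
 \end{cases}
\]
Indeed, the first line is part ii) of the lemma at level $k-1$ with $u=0$. The second and third lines are part i) with $u=s-\theta$ and $u=0$. The last line is part ii) with $u=T-\theta$.

The ratio $(T+\theta)/e(\theta)$ is greater than $1$. So it increases on the first and third intervals and decreases on the other two. Its maximum is therefore attained at $\theta_1$ or $\theta_2$, and
\begin{equation}\label{eq:Lambda}
 \B(x)\ge x^{1/\Lambda+o(1)},\qquad
 \Lambda=\max\Bigl(\frac{T+\theta_1}{m},\ \frac{T+\theta_2}{2n}\Bigr).
\end{equation}

For the $B_6$ sequence of Proposition \ref{prop:six} we have $\theta_1=17$ and $\theta_2=28$, so $\Lambda=\max(49/5,\,60/6)=10$. As $10<6\cdot\frac{3+\sqrt{17}}4$, this proves the theorem for $h=6$.

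Let $h\ge7$. For the $B_h$ sequence of Proposition \ref{prop:general}, write $\sigma=2n/m$. The two quantities in \eqref{eq:Lambda} become
\[
 L_1(\sigma)=\Bigl(h-1-\frac\delta2\Bigr)\sigma+\frac{h+\delta}2+1,\qquad
 L_2(\sigma)=h+1-\delta+\frac{h-2+\delta}{\sigma}.
\]
The function $L_1$ is increasing and $L_2$ is decreasing, with $L_1(1)<L_2(1)$ and $L_1(2)>L_2(2)$. So $\max(L_1,L_2)$ is smallest at the point of $(1,2)$ where they meet. Eliminating $\sigma$, we see that their common value there is the larger root of
\[
 \Bigl(\lambda-\frac{h+\delta}2-1\Bigr)(\lambda-h-1+\delta)=\Bigl(h-1-\frac\delta2\Bigr)(h-2+\delta).
\]
This root is the number $\lambda_h$ in \eqref{eq:lambda}. The available ratios $2n/m$ are dense in $(1,2)$, so we can fix $m$ and $n$ with $1/\Lambda>1/\lambda_h-\epsilon$. Then \eqref{eq:Lambda} gives $\B(x)\gg x^{1/\lambda_h-\epsilon}$.

It remains to bound $\lambda_h$. Taking $\sigma=5/4$ gives
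\[
 \lambda_h\le\max\Bigl(\frac{14h-2-\delta}8,\ \frac{9h-3-\delta}5\Bigr)<2h-2\qquad(h\ge7).
\]
Finally let $\sigma_0=\frac{1+\sqrt{17}}4$ and $\beta=\frac{3+\sqrt{17}}4$, so that $\beta=\sigma_0+\frac12=1+\frac1{\sigma_0}$. Then
\begin{align*}
 L_1(\sigma_0)&=\beta h-\Bigl(1+\frac\delta2\Bigr)(\sigma_0-1),\\
 L_2(\sigma_0)&=\beta h-\Bigl(\frac2{\sigma_0}-1\Bigr)-\delta\Bigl(1-\frac1{\sigma_0}\Bigr).
\end{align*}
Both are less than $\beta h$, so $\lambda_h<\beta h$. Since $1/\beta=\frac{\sqrt{17}-3}2$, the theorem follows. \qed

\section{Proof of Lemma \ref{lem:count}}\label{sec:count}

We have to count the irreducible polynomials whose values lie in the sets $R_k(\theta)$. This is a standard application of Weil's bound, which we use in the following form \cite[Theorem 5.41]{LN}. Let $\xi$ be a multiplicative character of order $e>1$ of a finite field $M$, with $\xi(0)=0$. Let $w\in M[t]$ be a monic polynomial which is not an $e$-th power and has $N$ distinct roots in its splitting field. Then
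\begin{equation}\label{eq:weil}
 \Bigl|\sum_{\alpha\in M}\xi(w(\alpha))\Bigr|\le(N-1)|M|^{1/2}.
\end{equation}

\subsection{Values of irreducible polynomials}

For a nonempty subset $S$ of a finite abelian group, expand its indicator function in characters as $1_S=\sum_\chi a_\chi\chi$, and put $\|S\|=\sum_\chi|a_\chi|\ge1$. We recall some elementary facts. A subgroup has norm $1$. The norm is invariant under automorphisms, and $\|S\cap S'\|\le\|S\|\,\|S'\|$. The preimage of an interval under a surjective homomorphism onto $\Z/\ell\Z$, $\ell\ge2$, has norm $O(\log\ell)$, by summing a geometric series.

\begin{lem}\label{lem:equi}
Let $L$ be a finite field with $|L|>2$, let $\omega_1,\dots,\omega_N\in L$ be distinct and let $d\ge2$. Let $S\subset(L^*)^N$ have density $\rho>0$. The number of monic irreducible $p\in L[t]$ of degree $d$ with $(p(\omega_1),\dots,p(\omega_N))\in S$ is
\[
 \frac{\rho}{d}\,|L|^d+O_N\bigl(\|S\|\,|L|^{d/2}\bigr).
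\]
\end{lem}

\begin{proof}
Let $M$ be the extension of $L$ of degree $d$, with norm map $\nu\colon M\to L$. For $\alpha\in M\setminus\{\omega_1,\dots,\omega_N\}$ put
\[
 v(\alpha)=(\nu(\omega_1-\alpha),\dots,\nu(\omega_N-\alpha)).
\]
If $\alpha$ generates $M$ over $L$ and has minimal polynomial $p$, then $v(\alpha)=(p(\omega_i))_i$. Each $p$ comes from $d$ values of $\alpha$, and at most $2|L|^{d/2}$ elements fail to generate $M$. So it suffices to count the $\alpha$ with $v(\alpha)\in S$.

Let $\eta$ generate the character group of $L^*$. The norm is surjective, so $\xi=\eta\circ\nu$ has order $e=|L|-1$. A nontrivial character $\chi$ of $(L^*)^N$ has the form $(\eta^{z_1},\dots,\eta^{z_N})$ with $1\le z_i\le e$, not all $z_i$ being equal to $e$. Then
\[
 \chi(v(\alpha))=\xi(-1)^{z_1+\cdots+z_N}\,\xi(w(\alpha)),\qquad w(t)=\prod_i(t-\omega_i)^{z_i},
\]
and $w$ is not an $e$-th power. By \eqref{eq:weil}, $|\sum_\alpha\chi(v(\alpha))|\le N|L|^{d/2}$. In the expansion of $\sum_\alpha1_S(v(\alpha))$, the trivial character contributes $\rho(|L|^d-N)$. The others contribute at most $N\|S\|\,|L|^{d/2}$ in absolute value.
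\end{proof}

\subsection{Estimates for the two families}

Write $Q=Q_k$ and $L=K_{k+1}$, so that $|L|=Q^2$ and $L^*/K_k^*$ is cyclic of order $Q+1$. For $2\le\theta\le T$ let
\[
 S(\theta)=\{v\in R_k(\theta):\ v_2/v_1\text{ is a cube in }L\}.
\]
With $i$ and $y$ as in \eqref{eq:R}, the set $R_k(\theta)$ is a Cartesian product. Its first $i\ge2$ coordinates range over $L^*$. The next one, if $i<T$, ranges over $y$ consecutive classes of $L^*/K_k^*$, starting with the trivial class. The remaining ones range over $K_k^*$.

The cubes have index $3$ in $L^*$. Hence $S(\theta)$ has density
\[
 \tfrac13\,y\,(Q+1)^{i-T}\gg Q^{\theta-T}
\]
in $(L^*)^T$. It is either a subgroup or the intersection of a subgroup with the preimage of an interval, so its norm is $O(\log Q)$. In the same way, if $\theta\le s$, the projection $S'(\theta)$ of $S(\theta)$ on the first $s$ coordinates has density $\gg Q^{\theta-s}$ in $(L^*)^s$ and norm $O(\log Q)$.

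By Lemma \ref{lem:digits} ii), for $f\in\Pp\cup\E$,
\begin{equation}\label{eq:size}
 V(f)\in S(\theta)\ \Longrightarrow\ b_f\le(h+1)\bigl(\psi(V(f))+1\bigr)\le C_kQ^{T+\theta}.
\end{equation}
Distinct members of the same family give distinct integers, because $m,n\le s$ and a monic polynomial of given degree at most $s$ is determined by $s$ of its values.

\begin{proof}[Proof of Lemma \ref{lem:count}]
i) Let $\theta=s-u\ge m$. We apply Lemma \ref{lem:equi} with $d=n$, the points $1^2,\dots,s^2$ and the set $S'(\theta)$. The main term is $\gg Q^{2n-u}\ge Q^m$, and the error term is $O(Q^n\log Q)$. Since $m>n$, we obtain $\gg Q^{2n-u}$ polynomials $g$.

Each of them belongs to $\mathcal I_n$, because $n$ is odd. For $f=g(t^2)$ we have
\[
 V(f)=(g(1^2),\dots,g(s^2),1,\dots,1)\in S(\theta).
\]
In particular $f$ is admissible, so $f\in\E$. The claim follows from \eqref{eq:size}.

ii) Let $\theta=T-u\ge s$. The vector $V(p)$ is the image of $(p(\omega))_{\omega\in\Omega}$ under a fixed automorphism of $(L^*)^T$. We apply Lemma \ref{lem:equi} with $d=m$, the points of $\Omega$ and the preimage of $S(\theta)$ under this automorphism. The main term is $\gg Q^{2m-u}\ge Q^{2n}$, and the error term is $O(Q^m\log Q)$. Since $2n>m$ and $m$ is odd, we obtain $\gg Q^{2m-u}$ polynomials $p\in\Pp$ with $V(p)\in S(\theta)$. The claim follows from \eqref{eq:size} and \eqref{eq:half}.
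\end{proof}

\end{document}
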